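\documentclass{amsart}
\usepackage{mathptmx, amssymb, enumerate, colonequals}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{theorem}

\def\add{\operatorname{add}}
\def\ann{\operatorname{ann}}
\def\Ass{\operatorname{Ass}}
\def\Ind{\operatorname{Ind}}
\def\Kos{\operatorname{Kos}}
\def\rank{\operatorname{rank}}
\def\Spec{\operatorname{Spec}}
\def\Tr{\operatorname{Tr}}
\def\GL{\operatorname{GL}}
\def\SL{\operatorname{SL}}
\def\fraka{\mathfrak{a}}
\def\frakm{\mathfrak{m}}
\def\frakn{\mathfrak{n}}
\def\frakp{\mathfrak{p}}
\def\frakq{\mathfrak{q}}
\def\frakt{\mathfrak{t}}
\def\calC{\mathcal{C}}
\def\calF{\mathcal{F}}
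\def\calH{\mathcal{H}}
\def\calL{\mathcal{L}}
\def\FF{\mathbb{F}}
\def\NN{\mathbb{N}}
\def\QQ{\mathbb{Q}}
\def\ZZ{\mathbb{Z}}
\def\ge{\geqslant}
\def\le{\leqslant}
\def\phi{\varphi}
\def\to{\longrightarrow}
\def\mapsto{\longmapsto}

\begin{document}
\title{Frobenius summands of modular invariant rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a perfect field of characteristic $p>0$, and let $G$ be a finite group acting linearly on $R\colonequals K[x_1,\dots,x_n]$. We prove that the number and the ranks of the indecomposable equivariant summands of $R^{1/p^e}$, taken up to isomorphism and shift, are bounded independently of $e$. It follows that $R^G$ has finite $F$-representation type whenever $K$ is algebraic over $\FF_p$; this answers a question of Hashimoto and Singh. It also follows, over any field, that each local cohomology module $H^k_\fraka(R^G)$ has finitely many associated primes. For groups without pseudoreflections, we determine exactly when $R^G$ has finite $F$-representation type, and exactly when it is $F$-pure.
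\end{abstract}
\maketitle

\section{Introduction}

Let $K$ be a perfect field of characteristic $p>0$, and let $G$ be a finite subgroup of $\GL_n(K)$, acting by linear substitutions on $R\colonequals K[x_1,\dots,x_n]$. We write $q$ for a power of $p$. When $p$ does not divide the order of $G$, the Frobenius endomorphism of the invariant ring is well understood: by Smith and Van den Bergh~\cite{SV}, the $R^G$-module $(R^G)^{1/q}$ is a direct sum of shifts of the modules
\[
(R\otimes_K U)^G,
\]
for $U$ an irreducible representation of $G$. Only finitely many indecomposable summands occur as $q$ varies, which is to say that $R^G$ has \emph{finite $F$-representation type}, or FFRT. Moreover, $R^G$ is $F$-pure, and its local cohomology modules have finitely many associated primes. All three facts rest on averaging over $G$, and the first two can fail in the \emph{modular} case, where $p$ divides $|G|$. Hashimoto and Singh~\cite{HS} proved FFRT for monomial actions, and gave a counterexample over the algebraic closure of $\FF_3(t)$. They left open whether FFRT always holds over $\overline{\FF}_p$, and in particular whether it holds for linear groups over finite fields.

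Our main result, Theorem~\ref{theorem:main}, applies to every finite linear group: up to isomorphism and shift, the indecomposable $G$-equivariant summands of the $R$-module $R^{1/q}$ have total rank bounded independently of $q$. The part of this statement that concerns degrees less than one recovers the finiteness theorem of Karagueuzian and Symonds~\cite{KS} on the $KG$-module structure of $R$; see Remark~\ref{remark:KS}.

In \S\ref{section:ffrt} we use Theorem~\ref{theorem:main} to answer the question of Hashimoto and Singh: $R^G$ has FFRT whenever the representation can be realized over a finite field. When $G$ has no pseudoreflections, the converse is true as well; see Theorem~\ref{theorem:ffrt}. In \S\ref{section:ass} we prove that $H^k_\fraka(R^G)$ has finitely many associated primes for all $G$, $\fraka$, and $k$, even when FFRT fails. In \S\ref{section:fpure} we prove, for $G$ without pseudoreflections, that $R^G$ is $F$-pure if and only if a Sylow $p$-subgroup of $G$ permutes a basis for the linear forms.

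The starting point for this work was the paper of Goel, Jeffries, and Singh~\cite{GJS}, where the transfer is used to describe the top local cohomology module of $R^G$. The plan of our induction, namely to divide by norms and then use relative transfers to pass to proper subgroups, is modeled on Symonds's proof~\cite{Symonds} of the Karagueuzian--Symonds theorem. That proof shows that certain complexes of $KG$-modules split in high degree. Over the ring of $q$-th powers our complexes do not split, and we bound the sizes of their minimal models instead. The required tools are collected in \S\ref{section:preliminary}, together with a discussion of earlier work.

\section{Preliminary remarks}
\label{section:preliminary}

Throughout, $K$ is a field of characteristic $p>0$, assumed perfect only where this is stated, and $q$ is a power of $p$. Unadorned tensor products are over $K$. The ring $R\colonequals K[x_1,\dots,x_n]$ has the standard grading, with homogeneous maximal ideal $\frakm$, and $G$ is a finite subgroup of $\GL_n(K)=\GL({[R]}_1)$. A \emph{pseudoreflection} is an element $g$ for which $g-1$ has rank one.

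\subsection*{Equivariant modules}

Let $S$ be a $G$-stable graded $K$-subalgebra of $R$. An \emph{$(S,G)$-module} is a graded $S$-module with a degree-preserving action of $G$ satisfying $g(sm)=g(s)g(m)$. Maps of these are $S$-linear, equivariant, and degree-preserving. For a graded module $M$, with or without a group action, $\add M$ is the class of direct summands of finite direct sums of degree shifts of $M$. Set
\[
S_q\colonequals K[x_1^q,\dots,x_n^q].
\]
This is the $K$-span of the $q$-th powers in $R$, so it is $G$-stable and independent of the choice of coordinates. Let $\calC_q(G)$ be the category of $\ZZ$-graded $(S_q,G)$-modules that are free of finite rank over $S_q$. The \emph{rank} of an object is its rank over $S_q$; for example, $R$ is an object of rank $q^n$. Idempotents split in $\calC_q(G)$, and the spaces of maps are finite dimensional, so the Krull--Schmidt theorem holds; see~\cite{Krause}.

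If $M$ is in $\calC_q(G)$ and $U$ is a finite dimensional $KG$-module, then $M\otimes U$, with the diagonal action, is in $\calC_q(G)$. For a subgroup $H$, there is an additive functor $\Ind_H^G\colon\calC_q(H)\to\calC_q(G)$ that takes $M$ to $KG\otimes_{KH}M$, where $s(g\otimes m)=g\otimes g^{-1}(s)m$. It multiplies ranks by $[G:H]$. For $M$ in $\calC_q(G)$, viewed in $\calC_q(H)$ by restriction, one has a natural isomorphism
\[
\Ind_H^GM\ \cong\ M\otimes K[G/H].
\]

\subsection*{Frobenius roots}

Suppose $K$ is perfect, and set $A\colonequals R^G$. The rings $R^{1/q}$ and $A^{1/q}=(R^{1/q})^G$ are $\QQ$-graded, and we allow rational degree shifts when working with them. Taking $q$-th powers identifies the inclusion $R\subseteq R^{1/q}$ with $S_q\subseteq R$, compatibly with the action of $G$. The ring $A$ has \emph{FFRT} if there is a finitely generated graded $A$-module $M$ such that $A^{1/q}\in\add M$ for all $q$. Equivalently, the modules $A^{1/q}$ have, between them, finitely many indecomposable graded summands up to isomorphism and shift. The ring $A$ is \emph{$F$-pure} if $A\subseteq A^{1/p}$ is $A$-split; in that case each inclusion $A\subseteq A^{1/q}$ has a degree-preserving splitting.

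In the modular case, Hochster and Huneke~\cite[page~77]{HH} observed that permutation actions have $F$-pure invariant rings, while Singh~\cite{Singh} showed that $F$-purity can fail for finite symplectic groups. Monomial actions give rings that are $F$-pure and have FFRT by~\cite[\S4]{HS}. For general actions, Hashimoto and Symonds~\cite{HSy} found the limit of the classes of the modules $A^{1/q}$, normalized by rank; this limit does not detect summands of small multiplicity, and so does not decide FFRT. The stronger property of $F$-regularity is very restrictive: Chen~\cite{Chen} has proved that, for a $p$-group, it forces the invariant ring to be a polynomial ring.

We use the following form of descent, for which see~\cite[Lemma~2.2]{HS}; here $(-)^*$ is the $R$-dual.

\begin{lemma}
\label{lemma:descent}
Suppose $K$ is perfect, and $G$ has no pseudoreflections. Then $M\mapsto M^G$ is an equivalence from the category of finitely generated $\QQ$-graded $(R,G)$-modules that are reflexive over $R$, to that of finitely generated $\QQ$-graded reflexive $R^G$-modules. A quasi-inverse is $N\mapsto(R\otimes_{R^G}N)^{**}$.
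\end{lemma}

\subsection*{Relative transfer}

For a subgroup $H$ of $G$, the $R^G$-linear map $\Tr_H^G\colon R^H\to R^G$ takes $w$ to the sum of the elements $g(w)$, as $gH$ runs through $G/H$. The next lemma is part of a theorem of Fleischmann~\cite{Fleischmann}; the argument is the one used in~\cite[Lemma~2.2]{GJS}.

\begin{lemma}
\label{lemma:transfer}
Let $\frakp$ be the ideal of $R$ generated by the linear forms $g(x_i)-x_i$, for $g\in G$ and $1\le i\le n$. Then each element of $\frakp\cap R^G$ has a power in the ideal
\[
J\colonequals\sum_{H\subsetneq G}\Tr_H^G(R^H).
\]
\end{lemma}

\begin{proof}
Invariants and transfers commute with field extension, so assume that $K$ is algebraically closed. By the Nullstellensatz and lying over, it is enough to prove that a maximal ideal $\frakq$ of $R$ containing $J$ also contains $\frakp$. Let $H$ be the stabilizer of $\frakq$. Choose $w\notin\frakq$ lying in every other ideal of the orbit of $\frakq$. Replacing $w$ by $\prod_{h\in H}h(w)$, we may take it in $R^H$. Then $\Tr_H^G(w)\equiv w$ modulo $\frakq$, so $\Tr_H^G(w)\notin J$, and therefore $H=G$. As $G$ acts trivially on $R/\frakq=K$, we get $\frakp\subseteq\frakq$.
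\end{proof}

\subsection*{Betti numbers}

The \emph{radical} of $\calC_q(G)$ is the ideal of maps none of whose components between indecomposable summands is an isomorphism. The quotient $\overline{\calC}$ of $\calC_q(G)$ by its radical is a semisimple abelian category, whose simple objects are the indecomposables of $\calC_q(G)$. The quotient functor $M\mapsto\overline{M}$ is additive and full, and reflects isomorphisms. In particular, rank is a well-defined additive function on $\overline{\calC}$. For a complex $C$ in $\calC_q(G)$, possibly unbounded, set
\[
\beta_j^G(C)\colonequals\rank H_j(\overline{C})\qquad\text{and}\qquad\beta^G(C)\colonequals\sum_j\beta_j^G(C).
\]
These numbers are additive on direct sums, and are unchanged by homotopy equivalences and by shifts of the internal grading. One has $\beta_j^G(C)\le\rank C_j$. A termwise split exact sequence of complexes remains exact in $\overline{\calC}$, so it gives a long exact sequence there; hence $\beta_j^G$ is subadditive on such sequences.

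We use twice that a contractible subcomplex that is termwise a direct summand is a direct summand as a complex. Indeed, if $h$ is a contraction and $\pi$ is a termwise retraction, then $\partial h\pi+h\pi\partial$ is a retraction that commutes with the differential.

\begin{lemma}
\label{lemma:betti}
Let $C$ be a complex in $\calC_q(G)$.
\begin{enumerate}[\quad\rm(1)]
\item One has $C\cong C'\oplus C''$, where $C''$ is contractible and $\rank C'_j=\beta_j^G(C)$ for each $j$.
\item For each subgroup $H$, one has $\beta_j^G(C\otimes K[G/H])\le[G:H]\,\beta_j^H(C)$.
\item If $C$ is bounded, and $D$ is a complex of finite dimensional $KG$-modules, then
\[
\beta_j^G(C\otimes D)\le\sum_i\beta_{j-i}^G(C\otimes D_i)\qquad\text{and}\qquad
\beta_j^G(C\otimes D)\le\sum_i\beta_{j-i}^G(C_i\otimes D).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By semisimplicity, $\overline{C}_j=U_j\oplus\partial U_{j+1}\oplus W_j$, where $\partial$ is injective on $U_j$, and $W_j\cong H_j(\overline{C})$. Lift the inclusions of $U_j$ and $W_j$ to maps $u_j$ and $w_j$ in $\calC_q(G)$. Then
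\[
(u_j,\ \partial u_{j+1},\ w_j)\colon U_j\oplus U_{j+1}\oplus W_j\to C_j
\]
is an isomorphism, since it is one in $\overline{\calC}$. The first two summands form a contractible subcomplex, which splits off. This proves~(1).

For~(2), apply~(1) in $\calC_q(H)$, and then apply $\Ind_H^G$. For~(3), filter $D$, respectively $C$, by its brutal truncations, and use subadditivity. The filtration of $D$ may be taken finite, since only finitely many $D_i$ contribute to $C\otimes D$ in degrees $j-1$, $j$, and $j+1$.
\end{proof}

\subsection*{Koszul complexes}

Let $f=f_1,\dots,f_t$ be homogeneous elements of $R^G$ of positive degree. With the usual degree shifts, the Koszul complex $\Kos(f;R)$ is a complex in $\calC_q(G)$ for each $q$. Set
\[
b_q^G(f)\colonequals\beta^G\big(\Kos(f;R)\big),\qquad\text{computed in }\calC_q(G).
\]

\begin{lemma}
\label{lemma:koszul}
Let $u$ and $v$ be homogeneous elements of $R^G$ of positive degree.
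\begin{enumerate}[\quad\rm(1)]
\item One has $b_q^G(f,u)\le 2b_q^G(f)$, with equality if $u\in S_q$ or if $u\in(f)R^G$.
\item One has $b_q^G(f,uv)\le b_q^G(f,u)+b_q^G(f,v)$.
\item If $b_q^G(f)$ is bounded independently of $q$ for one homogeneous system of parameters $f$ for $R^G$, then the same holds for every such system.
\end{enumerate}
\end{lemma}

\begin{proof}
The complex $\Kos(f,u;R)$ is the cone of multiplication by $u$ on $\Kos(f;R)$, which gives the inequality in~(1). If $u\in(f)R^G$, this multiplication is null-homotopic. If $u\in S_q$, each of its components $M'\to M''$ between indecomposables has image in $uM''\neq M''$, so the multiplication is zero in $\overline{\calC}$. Equality follows in either case.

For~(2), use the long exact sequence in $\overline{\calC}$ relating the cones of two maps and of their composition. For~(3), let $f'$ be another homogeneous system of parameters, and choose $k$ such that the elements $f^k\colonequals f_1^k,\dots,f_n^k$ lie in $(f')R^G$. By~(1) and~(2),
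\[
2^nb_q^G(f')\ =\ b_q^G(f',f^k)\ \le\ 2^nb_q^G(f^k)\ \le\ 2^nk^nb_q^G(f).\qedhere
\]
\end{proof}

\section{Bounding the Frobenius summands}
\label{section:main}

\begin{theorem}
\label{theorem:main}
Let $K$ be a field of characteristic $p>0$, and let $G$ be a finite subgroup of $\GL_n(K)$, acting on $R\colonequals K[x_1,\dots,x_n]$. There is an integer $\rho$ with the following property: for each power $q$ of $p$, there is an object $M_q$ of $\calC_q(G)$ such that
\[
R\in\add M_q\qquad\text{and}\qquad\rank M_q\le\rho.
\]
\end{theorem}

Most of the proof concerns a nontrivial $p$-subgroup $P$ of $\GL_n(K)$, for which we fix some notation. Set $d\colonequals|P|$. After a change of coordinates, write
\[
R=K[x_1,\dots,x_r,\ y_1,\dots,y_c],
\]
where $y=y_1,\dots,y_c$ is a basis for $\sum_{g\in P}(g-1){[R]}_1$. The subring $K[y]$ is $P$-stable, and $g(x_i)-x_i$ is a linear form in $y$ for each $g\in P$. Set $\frakp\colonequals(y)R$. The norms
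\[
N_i\colonequals\prod_{g\in P}g(x_i),\qquad 1\le i\le r,
\]
are invariant, and satisfy $N_i\equiv x_i^d$ modulo $\frakp$. Let $z=z_1,\dots,z_c$ be a homogeneous system of parameters for $K[y]^P$. Replacing the $z_i$ by powers, Lemma~\ref{lemma:transfer} allows us to assume that
\begin{equation}
\label{equation:z}
z_i\ \in\ \sum_{H\subsetneq P}\Tr_H^P(R^H)\qquad\text{for each }i.
\end{equation}
With $N=N_1,\dots,N_r$, the sequence $z,N$ is a homogeneous system of parameters for $R$, and hence for $R^H$ for each subgroup $H$ of $P$.

For $q\ge d$, set
\[
T\colonequals K[x_1^q,\dots,x_r^q,\ y]\qquad\text{and}\qquad
B_q\colonequals\bigoplus_{0\le b_i<d}T\,x_1^{b_1}\cdots x_r^{b_r}.
\]
Both are $P$-stable. The ring $T$ contains the $z_i$ and is free over $S_q$, so $\Kos(z;B_q)$ is a complex in $\calC_q(P)$.

\begin{lemma}
\label{lemma:B}
For $q\ge d$, the following hold:
\begin{enumerate}[\quad\rm(1)]
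\item As a $(T,P)$-module, $R$ is a direct sum of $(q/d)^r$ shifts of $B_q$.
\item One has $b_q^P(z,N)\le 2^r\beta^P\big(\Kos(z;B_q)\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Set $m\colonequals q/d$, and let $\frakt$ be the homogeneous maximal ideal of $T$. In multi-index notation, the elements $N^ax^b$ with $0\le a_i<m$ and $0\le b_i<d$ map to the monomial basis of
\[
R/\frakt R\ =\ K[x_1,\dots,x_r]/(x_1^q,\dots,x_r^q).
\]
They are therefore a basis for the graded free $T$-module $R$. Hence $R=\bigoplus_aN^aB_q$, proving~(1).

For~(2), let $L$ be the Koszul complex on $t_1,\dots,t_r$ over $K[t_1,\dots,t_r]/(t_1^m,\dots,t_r^m)$, where $\deg t_i=d$ and $P$ acts trivially. It is a tensor product of $r$ complexes, each with two-dimensional homology, so its homology has dimension $2^r$. By~(1), replacing $t^a$ by $N^a$, for $0\le a_i<m$, gives isomorphisms of $(T,P)$-modules
\[
\phi\colon B_q\otimes L_j\to\Kos_j(N;R).
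\]
These commute with the differentials modulo $\frakt$, because $N_i^m\in\frakt R$. Write $L_j=U_j\oplus\partial U_{j+1}\oplus W_j$ as graded vector spaces, with $\partial$ injective on $U_j$ and $W_j\cong H_j(L)$. The map of $(T,P)$-modules
\[
(\phi,\ \partial\phi,\ \phi)\colon(B_q\otimes U_j)\oplus(B_q\otimes U_{j+1})\oplus(B_q\otimes W_j)\to\Kos_j(N;R)
\]
is an isomorphism modulo $\frakt$. Both sides are graded free $T$-modules of finite rank, so it is an isomorphism. The first two summands form a contractible subcomplex, which splits off. Thus $\Kos(N;R)$ is homotopy equivalent, as a complex of $(T,P)$-modules, to a complex $D$ with terms $B_q\otimes W_j$.

It follows that $\Kos(z,N;R)$ is homotopy equivalent to $\Kos(z;T)\otimes_TD$. The latter has a termwise split filtration whose factors are $2^r$ copies of $\Kos(z;B_q)$, up to shifts of the internal and homological degrees. Now use subadditivity.
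\end{proof}

We compare $P$ with its proper subgroups by means of the relative bar resolution. Let $X$ be the disjoint union of the $P$-sets $P/H$, for $H\subsetneq P$. Set $E_j\colonequals K[X^{j+1}]$ for $j\ge0$, with differential the alternating sum of the maps that omit a coordinate, and let $\epsilon\colon E_0\to K$ take each point of $X$ to $1$. Writing $(-)^\vee$ for the $K$-dual, we have three complexes of $KP$-modules, each with $E_0$ in homological degree zero:
\begin{align*}
E&\colon\quad\cdots\to E_1\to E_0\to0,\\
E^+&\colon\quad\cdots\to E_1\to E_0\xrightarrow{\ \ \epsilon\ \ }K\to0,\\
\widehat{E}&\colon\quad\cdots\to E_1\to E_0\xrightarrow{\ \epsilon^\vee\epsilon\ }E_0^\vee\to E_1^\vee\to\cdots.
\end{align*}
Since $P$ fixes no point of $X$, each term of $E$ and of $\widehat{E}$ is a direct sum of modules $K[P/H]$ with $H\subsetneq P$. On the other hand, a proper subgroup $H$ does fix a point of $X$, and inserting this point as the first coordinate gives a $KH$-linear contraction of $E^+$. As $\widehat{E}$ is obtained by splicing $E^+$ with its dual, it too is contractible over $KH$.

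\begin{proposition}
\label{prop:bounded}
Let $P$ be a finite $p$-subgroup of $\GL_n(K)$.
\begin{enumerate}[\quad\rm(1)]
\item For each homogeneous system of parameters $f$ for $R^P$, the numbers $b_q^P(f)$ are bounded independently of $q$.
\item If $P$ is nontrivial, there are decompositions $B_q\cong B'_q\oplus B''_q$ in $\calC_q(P)$, for $q\ge d$, such that $\rank B'_q$ is bounded independently of $q$, and $B''_q$ is a direct summand of $R\otimes K[X]$.
\end{enumerate}
\end{proposition}

\begin{proof}
We use induction on $|P|$. If $P$ is trivial, $\Kos(x_1,\dots,x_n;R)$ and $\Kos(x_1^q,\dots,x_n^q;S_q)$ are both graded $S_q$-free resolutions of $K$, so they are homotopy equivalent. Hence $b_q^P(x_1,\dots,x_n)\le2^n$, and Lemma~\ref{lemma:koszul}\,(3) gives~(1).

Now let $P$ be nontrivial, and take $q\ge d$. Write $B\colonequals B_q$ and $C\colonequals\Kos(z;B)$; the complex $C$ lives in homological degrees $0,\dots,c$. A quantity is called \emph{bounded} below if it is bounded independently of $q$.

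\emph{Step 1: $\beta^H(C)$ is bounded for each $H\subsetneq P$.} The elements $N_i^q$ lie in $S_q$, so Lemma~\ref{lemma:B}\,(1) and Lemma~\ref{lemma:koszul} give
\[
(q/d)^r\beta^H(C)\ =\ b_q^H(z)\ =\ 2^{-r}\,b_q^H(z,N_1^q,\dots,N_r^q)\ \le\ 2^{-r}q^r\,b_q^H(z,N).
\]
The factors $q^r$ cancel, and $b_q^H(z,N)$ is bounded by the inductive hypothesis.

Let $D$ be either $E$ or $\widehat{E}$. By Lemma~\ref{lemma:betti}\,(2) and~(3),
\begin{equation}
\label{equation:induced}
\beta_j^P(C\otimes D)\ \le\ \Big(\sum_{i=j-c}^{j}\dim_KD_i\Big)\max_{H\subsetneq P}\beta^H(C),
\end{equation}
so the left side is bounded for each fixed $j$.

\emph{Step 2: proof of {\rm(2)}.} Fix $i$, and use~\eqref{equation:z} to write $z_i=\sum_H\Tr_H^P(w_H)$, where $w_H\in R^H$ is homogeneous of the same degree as $z_i$. Let $h_H$ be a $KH$-linear contraction of $\widehat{E}$. The operator
\[
h\colonequals\sum_{H\subsetneq P}\ \sum_{gH\in P/H}g(w_H)\otimes g\,h_H\,g^{-1}
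\]
on $R\otimes\widehat{E}$ is $R$-linear and $P$-equivariant, and $\partial h+h\partial$ is multiplication by $z_i$. Thus the cone of $z_i$ on $R\otimes\widehat{E}$ is, as a complex of $(R,P)$-modules, the direct sum of $R\otimes\widehat{E}$ and a shift of it. Applying this to $z_1,\dots,z_c$ in turn, we see that $R\otimes\widehat{E}$ is a direct summand of $\Kos(z;R)\otimes\widehat{E}$. Take $\beta_0^P$, and divide by $(q/d)^r$ using Lemma~\ref{lemma:B}\,(1), to obtain
\[
\beta_0^P(B\otimes\widehat{E})\ \le\ \beta_0^P(C\otimes\widehat{E}).
\]
This is bounded by~\eqref{equation:induced}.

By Lemma~\ref{lemma:betti}\,(1), we may therefore write $B\otimes\widehat{E}=D'\oplus D''$, where $D''$ is contractible and $\rank D'_0$ is bounded. The image of $\epsilon^\vee\epsilon$ is a copy of the trivial module $K$, so
\[
B\ \cong\ \partial(B\otimes E_0)\ =\ \partial(D'_0)\oplus\partial(D''_0).
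\]
Let $B'_q$ and $B''_q$ be these two summands. The first has rank at most that of $D'_0$. Since $D''$ is contractible, the second is isomorphic to a direct summand of $D''_0$, hence of $B\otimes K[X]$, and hence of $R\otimes K[X]$.

\emph{Step 3: proof of {\rm(1)}.} The term $K$ of $E^+$ is a subcomplex in degree $-1$, with quotient $E$. Tensoring with $C$ and using the long exact sequence in $\overline{\calC}$, one has
\begin{equation}
\label{equation:two:terms}
\beta_j^P(C)\ \le\ \beta_j^P(C\otimes E)+\beta_{j-1}^P(C\otimes E^+).
\end{equation}
The first term on the right is bounded by~\eqref{equation:induced}. For $H\subsetneq P$, the complex $K[P/H]\otimes E^+$ is induced from a contractible complex of $KH$-modules. Hence $K[X]\otimes E^+$ is contractible, and so is $B''_q\otimes E^+$. It follows that $B\otimes E^+$ is homotopy equivalent to $B'_q\otimes E^+$. Since $C_i$ is a direct sum of $\binom{c}{i}$ shifts of $B$, Lemma~\ref{lemma:betti}\,(3) gives
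\[
\beta_{j-1}^P(C\otimes E^+)\ \le\ \sum_{i=0}^c\binom{c}{i}\big(\rank B'_q\big)\dim_KE^+_{j-1-i},
\]
which is bounded by Step~2. Summing~\eqref{equation:two:terms} over $0\le j\le c$ shows that $\beta^P(C)$ is bounded. Then $b_q^P(z,N)$ is bounded by Lemma~\ref{lemma:B}\,(2), and Lemma~\ref{lemma:koszul}\,(3) completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:main}]
We first construct the required object $M_q^P$ for a $p$-group $P$, by induction on $|P|$. If $P$ is trivial, take $M_q^P\colonequals S_q$. Otherwise take $M_q^P\colonequals R$ for $q<d$, and
\[
M_q^P\colonequals B'_q\ \oplus\ \bigoplus_{H\subsetneq P}\Ind_H^PM_q^H
\]
for $q\ge d$. The rank is bounded by Proposition~\ref{prop:bounded} and the inductive hypothesis. The class $\add M_q^P$ contains $R\otimes K[X]\cong\bigoplus_H\Ind_H^PR$, so it contains $B''_q$. It thus contains $B_q$, and hence $R$ by Lemma~\ref{lemma:B}\,(1).

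For general $G$, let $P$ be a Sylow $p$-subgroup. As $[G:P]$ is invertible in $K$, the object $R$ is a direct summand of $R\otimes K[G/P]\cong\Ind_P^GR$. Take $M_q\colonequals\Ind_P^GM_q^P$.
\end{proof}

\begin{remark}
\label{remark:KS}
An indecomposable summand of $R$ in $\calC_q(G)$ is concentrated in one residue class of degrees modulo $q$. Only its lowest component can lie in a degree less than $q$, and the dimension of that component is at most the rank of the summand. By Theorem~\ref{theorem:main}, the nonisomorphic indecomposable $KG$-summands of $\bigoplus_{j<q}{[R]}_j$ therefore have total dimension at most $\rho$. Letting $q$ grow, one recovers the theorem that $R$ has only finitely many indecomposable $KG$-summands up to isomorphism,~\cite{KS,Symonds}.
\end{remark}

\section{When is the $F$-representation type finite?}
\label{section:ffrt}

Let $\calL_\rho$ be the class of $\ZZ$-graded $(R,G)$-modules that are $R$-free of rank at most $\rho$, with a basis of elements having degrees in $\{0,\dots,n-1\}$. There are finitely many choices for the underlying graded free module. Once it is fixed, the action of $G$ is given by matrices $\Theta_g$, whose entries are forms of prescribed degrees, subject to
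\[
\Theta_1=I\qquad\text{and}\qquad\Theta_{gh}=\Theta_g\cdot g(\Theta_h).
\]
Thus $\calL_\rho$ is parametrized by the $K$-points of finitely many affine $K$-schemes of finite type.

\begin{corollary}
\label{corollary:family}
Suppose $K$ is perfect, and let $\rho$ be as in Theorem~\ref{theorem:main}. For each $q$, there is a module $L_q$ in $\calL_\rho$ with $(R^G)^{1/q}\in\add L_q^G$.
\end{corollary}

\begin{proof}
By Krull--Schmidt, we may take $M_q$ to be a direct sum of indecomposable summands of $R$, one for each isomorphism class up to shift. Each of these has an $S_q$-basis in degrees that lie in the interval $[0,nq)$ and are congruent modulo $q$. Shift each summand so that these degrees lie in $\{0,q,\dots,(n-1)q\}$. Transporting the direct sum along the isomorphism $S_q\to R$ given by $s\mapsto s^{1/q}$, and dividing degrees by $q$, we obtain $L_q\in\calL_\rho$ with $R^{1/q}\in\add L_q$. Now take invariants.
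\end{proof}

The first part of the next theorem answers the question raised in~\cite[\S1]{HS}. The second combines Lang's theorem with the idea behind the counterexample~\cite[Theorem~3.1]{HS}.

\begin{theorem}
\label{theorem:ffrt}
Let $K$ be a perfect field of characteristic $p>0$, and let $G$ be a finite subgroup of $\GL_n(K)$, acting on $R\colonequals K[x_1,\dots,x_n]$.
\begin{enumerate}[\quad\rm(1)]
\item If $G$ is conjugate in $\GL_n(\overline{K})$ to a subgroup of $\GL_n(\overline{\FF}_p)$, then $R^G$ has FFRT. In particular, $R^G$ has FFRT whenever $K$ is algebraic over $\FF_p$.
\item Conversely, if $R^G$ has FFRT and $G$ has no pseudoreflections, then $G$ is conjugate in $\GL_n(\overline{K})$ to a subgroup of $\GL_n(\overline{\FF}_p)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Set $A\colonequals R^G$. If $K$ is finite, then $\calL_\rho$ has finitely many isomorphism classes, and $A$ has FFRT by Corollary~\ref{corollary:family}.

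For an extension $K\subseteq K'$ of perfect fields, the invariant ring over $K'$ is $K'\otimes A$, and
\[
(K'\otimes A)^{1/q}\ =\ K'\otimes A^{1/q}.
\]
So FFRT passes from $A$ to $K'\otimes A$. If the extension is finite it also descends, by restriction of scalars, since $A^{1/q}$ is a graded $A$-summand of $K'\otimes A^{1/q}$. Under the hypothesis of~(1), the group $G$ becomes conjugate, over a finite extension $K'$ of $K$, to a group of matrices over a finite subfield of $K'$. Ascending from that subfield to $K'$, and descending to $K$, proves~(1).

For~(2), suppose $A^{1/q}\in\add M$ for all $q$, and set $M'\colonequals(R\otimes_AM)^{**}$. By Lemma~\ref{lemma:descent}, each $R^{1/q}$ lies in $\add M'$. Hence the $KG$-module $R^{1/q}/\frakm R^{1/q}$ is a direct summand of a direct sum of copies of the finite dimensional module $M'/\frakm M'$. For $q>1$, its component of degree $1/q$ is the $n$-dimensional representation $g\mapsto g^{(1/q)}$, where the exponent is applied to the entries of the matrix. By Krull--Schmidt, these representations fall into finitely many isomorphism classes, so two of them are isomorphic. Raising entries to a power of $p$, we find $q>1$ and $a\in\GL_n(K)$ with
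\[
g^{(q)}=aga^{-1}\qquad\text{for all }g\in G.
\]
By Lang's theorem~\cite{Lang}, one has $a=(b^{(q)})^{-1}b$ for some $b\in\GL_n(\overline{K})$. Then $(bgb^{-1})^{(q)}=bgb^{-1}$ for each $g$, i.e., $bGb^{-1}\subseteq\GL_n(\FF_q)$.
\end{proof}

Pseudoreflections have to be excluded in the second part:

\begin{example}
\label{example:transvection}
Let $K$ be the algebraic closure of $\FF_p(t)$, and let $G$ be the group of order $p^2$ generated by
\[
g\colonequals\begin{bmatrix}1&1\\0&1\end{bmatrix}
\qquad\text{and}\qquad
h\colonequals\begin{bmatrix}1&t\\0&1\end{bmatrix}.
\]
The relation $h-1=t(g-1)$ survives conjugation, so no conjugate of $G$ has entries in $\overline{\FF}_p$. Nonetheless $R^G$ has FFRT, being the polynomial ring in $x_1$ and the norm of $x_2$. The diagonal action on two copies of this representation has no pseudoreflections, and satisfies the same relation, so its invariant ring does not have FFRT.
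\end{example}

\section{Associated primes of local cohomology}
\label{section:ass}

Huneke~\cite{Huneke} asked whether local cohomology modules of Noetherian rings have finitely many associated primes. This holds for polynomial rings over fields~\cite{HuSh,Lyubeznik} and for their direct summands~\cite{NB}, which covers nonmodular invariant rings, including those of characteristic zero. It also holds for rings with FFRT~\cite{TT,HN,DQ}, though it fails for some $F$-regular hypersurfaces~\cite{SS}. Corollary~\ref{corollary:family} is enough to settle the question for all finite linear groups, whether or not the invariant ring has FFRT:

\begin{theorem}
\label{theorem:ass}
Let $K$ be a field of characteristic $p>0$, and let $G$ be a finite subgroup of $\GL_n(K)$, acting on $R\colonequals K[x_1,\dots,x_n]$. For each ideal $\fraka$ of $R^G$ and each integer $k$, the module $H^k_\fraka(R^G)$ has finitely many associated primes.
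\end{theorem}

We write $H^k(f;-)$ for Koszul cohomology; the elements $f$ need not be homogeneous in this section.

\begin{lemma}
\label{lemma:uniform}
Suppose $K$ is algebraically closed. Fix integers $k$ and $\rho$, and a finite sequence $f$ in $A\colonequals R^G$. Then the number of associated primes of the $A$-module $H^k(f;L^G)$ is bounded as $L$ varies in $\calL_\rho$.
\end{lemma}

\begin{proof}
Let $\Spec\Lambda$ be an integral closed subscheme of one of the schemes that parametrize $\calL_\rho$. By Noetherian induction, it suffices to find a bound at the $K$-points of some nonempty open subset; thus we may \emph{shrink}, i.e., invert a nonzero element of $\Lambda$, finitely many times. By generic freeness, given a map of finitely generated modules over a finitely generated $\Lambda$-algebra, we may shrink so that its kernel, image, and cokernel commute with passage to fibers.

Let $\calF$ be the free $\Lambda\otimes R$-module carrying the universal action of $G$. It is finitely generated over $\Lambda\otimes A$, and $\calF^G$ is the kernel of the map $\calF\to\bigoplus_g\calF$ with components $1-g$. After shrinking, the modules in question are therefore the fibers of $\calH\colonequals H^k(f;\calF^G)$.

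Primary decomposition gives an embedding of $\calH$ in a finite direct sum of finitely generated $\Lambda\otimes A$-modules, each with a single associated prime. After shrinking, this remains an embedding on fibers. So we may replace $\calH$ by a module with a single associated prime $\frakq$. If $\frakq\cap\Lambda\neq0$, then $\calH$ vanishes after shrinking. Otherwise, Noether normalization provides, after shrinking, a polynomial subring $\Lambda[u]=\Lambda[u_1,\dots,u_m]$ of $(\Lambda\otimes A)/\ann\calH$ over which this ring is finite. Zerodivisors on $\calH$ act nilpotently, so $\calH$ is torsion-free over $\Lambda[u]$, and embeds in $\Lambda[u]^\delta$ for some $\delta$. Shrinking once more, each fiber $\calH_0$ embeds $K[u]$-linearly in $K[u]^\delta$, where the $u_i$ act on $\calH_0$ through elements of $A$.

If $\frakp_1,\dots,\frakp_s$ are distinct associated primes of $\calH_0$, then $\bigoplus_iA/\frakp_i$ embeds in $\calH_0$. Each summand is a nonzero torsion-free $K[u]$-module, so $s\le\delta$.
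\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:ass}]
Set $A\colonequals R^G$. Recall that under restriction of scalars along a map of Noetherian rings, the associated primes of a module are replaced by their contractions. Applying this to $\overline{K}\otimes H^k_\fraka(A)$, we may assume that $K$ is algebraically closed.

Let $f=f_1,\dots,f_t$ generate $\fraka$, and write $f^q$ for $f_1^q,\dots,f_t^q$. Taking $q$-th roots identifies $H^k(f^q;A)$ with $H^k(f;A^{1/q})$, and one has $\frakp^{1/q}\cap A=\frakp$ for each prime $\frakp$ of $A$. With $L_q$ as in Corollary~\ref{corollary:family}, it follows that
\[
\Ass_AH^k(f^q;A)\ =\ \Ass_AH^k(f;A^{1/q})\ \subseteq\ \Ass_AH^k(f;L_q^G).
\]
By Lemma~\ref{lemma:uniform}, these sets have at most $s$ elements, for some $s$ independent of $q$. Now
\[
H^k_\fraka(A)\ =\ \varinjlim_qH^k(f^q;A).
\]
Suppose a prime $\frakp$ is the annihilator of an element $\eta$ of the limit. Since $\frakp$ is finitely generated, it is the annihilator of a representative of $\eta$ in $H^k(f^q;A)$ for all large $q$. Any finite set of associated primes of $H^k_\fraka(A)$ is thus contained in $\Ass_AH^k(f^q;A)$ for some $q$. Hence $H^k_\fraka(A)$ has at most $s$ associated primes.
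\end{proof}

\section{When is the invariant ring $F$-pure?}
\label{section:fpure}

In the absence of pseudoreflections, the observation of Hochster and Huneke on permutation actions has a converse:

\begin{theorem}
\label{theorem:fpure}
Let $K$ be a perfect field of characteristic $p>0$, and let $G$ be a finite subgroup of $\GL_n(K)$, without pseudoreflections, acting on $R\colonequals K[x_1,\dots,x_n]$. Then $R^G$ is $F$-pure if and only if a Sylow $p$-subgroup of $G$ permutes a basis for ${[R]}_1$.
\end{theorem}

The proof shows that a high power of Frobenius, restricted to linear forms, factors through a permutation module. Factorizations of this kind, for finitely generated $\FF_p$-algebras, appear in the work of De Clercq and Florence~\cite{DF}; we derive the one that we need from Proposition~\ref{prop:bounded}. Note that for a $p$-group $P$, each module $K[P/H]$ has a one-dimensional socle, and is therefore indecomposable. By Krull--Schmidt, direct summands of finite dimensional permutation $KP$-modules are again permutation modules.

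\begin{proposition}
\label{prop:permutation}
Suppose $K$ is perfect, and let $P$ be a finite $p$-subgroup of $\GL_n(K)$. If the inclusion of $KP$-modules ${[S_q]}_q\subseteq{[R]}_q$ splits for each $q$, then $P$ permutes a basis for ${[R]}_1$.
\end{proposition}

\begin{proof}
We use induction on $|P|$, and may assume that $P$ is nontrivial. The hypothesis passes to subgroups, so each proper subgroup permutes a basis for ${[R]}_1$, and hence the monomials in that basis. With the notation of \S\ref{section:main}, it follows that ${[R]}_j\otimes K[X]$ is a permutation $KP$-module for each $j$. Set
\[
B^\circ\colonequals\bigoplus_{0\le b_i<d}K[y]\,x_1^{b_1}\cdots x_r^{b_r}.
\]

We claim that ${[B^\circ]}_j$ is a permutation module for all large $j$. Take $B'_q$ and $B''_q$ as in Proposition~\ref{prop:bounded}, with $\rank B'_q\le s$ for all $q\ge d$. For $j<q$, one has
\[
{[B^\circ]}_j\ =\ {[B_q]}_j\ \cong\ {[B'_q]}_j\oplus{[B''_q]}_j.
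\]
The second summand is a permutation module, being a direct summand of ${[R]}_j\otimes K[X]$. Since $B'_q$ is $S_q$-free on at most $s$ elements of nonnegative degree, the first summand is nonzero for at most $s$ values of $j<q$. As $q$ is arbitrary, there are at most $s$ values of $j$ in all for which ${[B^\circ]}_j$ is not a permutation module. This proves the claim; let $\ell\ge1$ exceed all these values.

Reducing modulo $\frakp=(y)R$ shows that the elements $N^ax^b$, with $a\in\NN^r$ and $0\le b_i<d$, form a $K[y]$-basis for $R$. Thus $R=\bigoplus_aN^aB^\circ$, and each graded component of
\[
R'\colonequals\bigoplus_{a\in\NN^r}N^a\big(K\oplus{[B^\circ]}_{\ge\ell}\big)
\]
is a permutation module. Note that $R'$ contains $K[N]$ as well as $\frakp^\ell$. Take $q\ge d\ell$. Then the elements $y_i^q$ and
\[
x_i^q-N_i^{q/d}\ =\ (x_i^d-N_i)^{q/d}
\]
lie in $\frakp^\ell$, so ${[S_q]}_q\subseteq{[R']}_q\subseteq{[R]}_q$. By the hypothesis, ${[S_q]}_q$ is a direct summand of ${[R']}_q$, and so has a basis permuted by $P$. The $q$-th roots of its elements form the required basis for ${[R]}_1$.
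\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:fpure}]
Let $P$ be a Sylow $p$-subgroup. Suppose $R^G$ is $F$-pure. By Lemma~\ref{lemma:descent}, a degree-preserving splitting $(R^G)^{1/q}\to R^G$ extends to a map of $(R,G)$-modules $R^{1/q}\to R$, and this takes $1$ to $1$. Passing to $q$-th powers, the inclusion $S_q\subseteq R$ splits in $\calC_q(G)$ for each $q$. Proposition~\ref{prop:permutation} now applies to $P$.

Conversely, suppose that $P$ permutes the variables. Let $\pi\colon R^{1/p}\to R$ be the $R$-linear map that fixes the monomials with integer exponents, and kills the other monomials. It is $P$-equivariant, so it takes $(R^G)^{1/p}$ into $R^P$. Then $[G:P]^{-1}\Tr_P^G\circ\,\pi$ splits the inclusion $R^G\subseteq(R^G)^{1/p}$.
\end{proof}

\begin{remark}
By~\cite[Theorem~4.4]{GJS}, the $a$-invariants of $R^G$ and $R$ agree precisely when $G$ lies in $\SL_n(K)$ and has no pseudoreflections. For such a group, $R^G$ is quasi-Gorenstein by~\cite{Braun}, so it is $F$-pure exactly when Frobenius acts injectively on $H^n_\frakn(R^G)$, for $\frakn$ the homogeneous maximal ideal. Theorem~\ref{theorem:fpure} thus determines when this action is injective.
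\end{remark}

\begin{example}
Let $K$ be perfect, and let $G$ be generated by a matrix of order $p$ that is not a pseudoreflection. Its Jordan form has entries in $\FF_p$, so $R^G$ has FFRT by Theorem~\ref{theorem:ffrt}. By Theorem~\ref{theorem:fpure}, the ring $R^G$ is $F$-pure if and only if every Jordan block has size $1$ or $p$.

Theorem~\ref{theorem:fpure} does not extend to groups with pseudoreflections: the group of order $p^2$ in Example~\ref{example:transvection} cannot permute a basis of a two-dimensional space, yet its invariant ring is a polynomial ring, and hence is $F$-pure.
\end{example}

\end{document}
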